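\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Csp}{CSP}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bB}{\mathfrak B}
\newcommand{\cC}{\mathscr C}
\newcommand{\cD}{\mathscr D}
\newcommand{\opp}{\mathrm{pp}}
\newcommand{\oll}{\mathrm{ll}}
\newcommand{\Sol}{\mathrm{S}}

\title{Structures coordinatised by finite sets and dense orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{constraint satisfaction problem, homogeneous structure, wreath product, temporal constraint, Maltsev operation, polynomial-time tractability}

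\begin{document}

\begin{abstract}
A \emph{tower} is a homogeneous structure whose elements are described by a bounded number of successive choices, each from a finite set, a dense linear order, or an infinite set without structure. We prove that every first-order expansion of a tower with a finite signature primitively positively constructs all finite structures and has an NP-complete constraint satisfaction problem, or has a constraint satisfaction problem in P. Towers are closed under disjoint unions, direct products, and lexicographic products, and every structure interpretable in $(\Q;<)$ is a first-order reduct of one. All tractable cases are solved by nested singleton tests on top of a Maltsev relaxation. The proof does not use the finite-domain dichotomy theorem, which is a special case.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorem of Bulatov~\cite{Bul17} and Zhuk~\cite{Zhu20}, the constraint satisfaction problem (CSP) of a finite structure is in P unless the structure primitively positively constructs all finite structures. Bodirsky and Pinsker conjectured that the same holds for reducts of finitely bounded homogeneous structures (see~\cite{BPP21,BOP18,Book}). Their conjecture is open. It is known for the first-order reducts of $(\mathbb N;=)$ and of $(\Q;<)$~\cite{BK08,BK10}, but it is not known to pass from these two structures to the structures that they interpret.

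Bodirsky and Bodor~\cite{BB26} propose to approach such classes as one approaches permutation groups, starting from the primitive case. They prove the conjecture for structures preserved by a primitive action of $\Sym(\mathbb N)$. Such a programme also needs a way to assemble primitive pieces. This is a substantial problem even when the pieces are well understood. An algorithm for a quotient and an algorithm for its classes do not directly combine, because a solution in the quotient need not lift. For finite structures this is a central difficulty in the dichotomy theorem. Dense orders add a second one: their polymorphisms need not act on orbits of tuples, so the reduction to finite domains from~\cite{BM18} does not apply.

Some ways of assembling pieces have been treated. Bodor~\cite{Bod22} proved the conjecture for $\omega$-categorical monadically stable structures, in which no order occurs. Bodirsky, Jonsson, Martin, Mottet, and Semani\v sinov\'a~\cite{BJMMS24} proved it for first-order expansions of algebraic powers of $(\Q;<)$, in which there is no nesting and no finite quotient. Finite-on-top-of-temporal structures are studied in~\cite{BG26} from the point of view of fixed-point logic. In this article we allow finite sets, pure sets, and dense orders to alternate any fixed number of times.

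\subsection{Contributions}
An element of a \emph{tower} (Definition~\ref{def:tower}) is specified level by level. At each level we choose a label from a finite set and then finitely many points on \emph{lines}, which are copies of $(\Q;<)$ or $(\Q;\neq)$. The number of points depends on the labels, and the lines may depend on all earlier choices. The relations of the tower test labels, compare points on a common line, and express that two elements agree up to a given level.

\begin{thm}\label{thm:main}
Let $\bB$ be a first-order expansion of a tower, with a finite signature. Then $\bB$ primitively positively constructs all finite structures and $\Csp(\bB)$ is NP-complete, or $\Csp(\bB)$ is in P.
\end{thm}

Towers of height one already account for all continuous oligomorphic actions of $\Aut(\Q;<)$, transitive or not. Write $\Q^m_\nearrow$ for the set of increasing $m$-tuples of rationals. The description of the definable equivalence relations on $\Q^m_\nearrow$ in~\cite[Section~5.2]{BB26} shows that every structure interpretable in $(\Q;<)$ is isomorphic to an $\Aut(\Q;<)$-invariant structure on a finite disjoint union of such sets.

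\begin{cor}\label{cor:actions}
Let $\bB$ be a structure with a finite signature on $\Q^{m_1}_\nearrow\sqcup\dots\sqcup\Q^{m_n}_\nearrow$ which is preserved by $\Aut(\Q;<)$. Suppose that the following are primitively positively definable in $\bB$: each summand, the relation of lying in the same summand, and the coordinate comparisons $a_i<b_j$ and $a_i=b_j$ between any two summands. Then the conclusion of Theorem~\ref{thm:main} holds for $\bB$.
\end{cor}

We need the relations of the tower to be available as constraints. In particular, we do not settle the conjecture for all structures interpretable in $(\Q;<)$, or in $(\mathbb N;=)$.

Our algorithm searches for a \emph{guide}: a family of local solutions which passes a Maltsev relaxation, and still does so after a bounded number of values have been fixed. Polymorphisms can be applied to guides as if they were solutions. We show by induction on the tower that a sufficiently deep guide implies a solution. The main idea is to apply the induction hypothesis to an auxiliary instance whose solutions are \emph{endomorphisms} of the given instance. If the top level has affine quotients, these endomorphisms force the core of the instance to have a Maltsev polymorphism (Lemma~\ref{lem:maltsev}), so we never have to decide which solution of the quotient lifts. If the top level consists of lines, they let us fix the order of the points one block at a time, without accumulating a loss of depth (Section~\ref{sect:lines}).

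Several ingredients come from earlier work. The instance of endomorphisms goes back to Mar\'oti~\cite{Mar} and is used in~\cite{Bul17}. Reduction to strong subuniverses is due to Barto and Kozik~\cite{BaKo14} and Zhuk~\cite{Zhu20,Zhu21}. Building an order from the bottom is the method of Bodirsky and K\'ara~\cite{BK10}. Our relaxation is a free structure in the sense of~\cite{BBKO21}, and we run it on a finite sample as in~\cite{BMT13}. Singleton tests on top of algebraic relaxations are used for finite templates in~\cite{Zhu25,Bod26} and for temporal templates in~\cite{Mot25}.

We rely on the algebraic classifications from~\cite{BK08,BK10}, on the basic properties of strong subuniverses~\cite{Zhu21}, and on the algorithm for Maltsev constraints~\cite{BD06}. We do not use the theorem of Bulatov and Zhuk. For towers without lines, Sections~\ref{sect:guides} and~\ref{sect:labels} give a proof of it.

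\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$. Structures are relational and may have finitely many sorts. An operation on such a structure has one component for each sort, and is applied to tuples entry by entry. We refer to~\cite{Book} for standard notions.

\subsection{Concepts from constraint satisfaction}
A \emph{trivialisation} of a structure is a map $\xi$ that assigns an index $\xi(f)\in[n]$ to each $n$-ary polymorphism $f$, such that
\begin{itemize}
\item if $g(x_1,\dots,x_m)=f(x_{\pi(1)},\dots,x_{\pi(n)})$, then $\xi(g)=\pi(\xi(f))$;
\item there is a finite set $Z$ such that $\xi(f)=\xi(g)$ whenever $f$ and $\alpha g$ agree on $Z$ for some automorphism $\alpha$.
\end{itemize}
A structure without a trivialisation is called \emph{tame}. A trivialisation is a uniformly continuous minion homomorphism to the projections. Hence an $\omega$-categorical structure which is not tame primitively positively constructs all finite structures~\cite{BOP18}.

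Conversely, suppose that an $\omega$-categorical model-complete core primitively positively interprets the template of positive 1-in-3-SAT with parameters $c$. Then it has a trivialisation: compose $f$ with an automorphism that takes $f(c,\dots,c)$ to $c$, and let $\xi(f)$ be the index of the projection induced on the interpreted structure.

\subsection{Concepts from universal algebra}
Subuniverses are assumed to be nonempty. A subuniverse $B$ of a finite idempotent algebra $A$ is
\begin{itemize}
\item \emph{binary absorbing} if $t(A,B)\cup t(B,A)\subseteq B$ for some binary term $t$;
\item \emph{central} if it is absorbing and, for $a\in A\setminus B$, the subalgebra generated by $(\{a\}\times B)\cup(B\times\{a\})$ does not contain $(a,a)$;
\item \emph{PC} if it equals $A$ or is a class of a congruence whose quotient is a product of polynomially complete algebras without proper binary absorbing or central subuniverses.
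\end{itemize}
We use these three kinds of \emph{strong} subuniverses only through the following theorem.

\begin{thm}[Zhuk~{\cite[Section~3]{Zhu21}}]\label{thm:strong}
Let $A_1,\dots,A_n$ be finite idempotent algebras with a common Taylor term.
\begin{enumerate}
\item If $|A_1|>1$, then $A_1$ has a proper strong subuniverse or an affine quotient with more than one element.
\item Fix one of the three kinds. If it is PC, assume that no $A_i$ has a proper binary absorbing or central subuniverse. Let $R\leq\prod_iA_i$ be subdirect, and let $B_i$ be a subuniverse of $A_i$ of the fixed kind, possibly $A_i$ itself. Suppose that the projection of $R$ to any two coordinates $i,j$ meets $B_i\times B_j$. Then $R\cap\prod_iB_i$ is nonempty, and its projection to each $A_i$ is a subuniverse of the fixed kind.
\end{enumerate}
\end{thm}

A \emph{Maltsev operation} satisfies $m(x,x,y)=m(y,x,x)=y$. Finitely many finite affine algebras with a common Taylor term have a common Maltsev term, because their product is abelian and Taylor, and hence affine~\cite{HM88}.

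\subsection{Operations on the rationals}
The binary operations $\opp$ and $\oll$ of~\cite{BK10} both satisfy
\begin{equation}\label{eq:wall}
w(a,b)<w(a',b')\quad\text{if}\quad (a\leq0\text{ and }a<a')\text{ or }(a,a'>0\text{ and }b<b').
\end{equation}
The operation $\opp$ has the additional property that
\begin{equation}\label{eq:pp}
w(a,b)\text{ depends only on $a$ if $a\leq0$, and only on $b$ if $a>0$.}
\end{equation}
We say that an operation $w$ on $\Q$ \emph{realises} a Boolean operation $\beta$ if for all $a_1,\dots,a_n\geq0$ we have $w(a_1,\dots,a_n)\geq0$, with equality exactly when $\beta(a_1=0,\dots,a_n=0)$ is true.

\begin{thm}[Bodirsky and K\'ara~\cite{BK08,BK10}; see~{\cite[Chapters~7 and~12]{Book}}]\label{thm:BK}
A tame first-order expansion of $(\Q;\neq)$ has a binary injective polymorphism. After possibly reversing the order, a tame first-order expansion of $(\Q;<)$ is preserved by $\oll$, or it is preserved by $\opp$ and by an operation that realises $x\vee y$, $x\wedge y$, or $x\oplus y\oplus z$.
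\end{thm}

The last alternative is usually stated with the operations $\min$, $\mathrm{mi}$, and $\mathrm{mx}$. Each of them generates $\opp$. In a relation that they preserve, the sets of coordinates where tuples attain their minimum are closed under union, nonempty intersection, and nonempty symmetric difference, respectively. Apply this to the relation formed by the restrictions of the polymorphisms to $S^n$, where $S\subseteq\Q_{\geq0}$ is finite and contains $0$. Starting from the projections and using compactness, we obtain the form above.

\section{Towers}

\subsection{Definition and Examples}
A \emph{frame} of height $h$ is a finite forest of rooted trees whose leaves all have depth $h$, with the following data. Every node other than a root carries a finite, possibly empty, set of \emph{positions}. The \emph{level} of a position is the depth of its node. Every position $i$ has a \emph{colour} $\kappa(i)$ and a \emph{context}, which is a tuple of positions of proper ancestors of its node. Positions of equal colour have equal level, and each colour is declared \emph{ordered} or \emph{unordered}.

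An \emph{element} $a$ consists of a branch from a root to a leaf, together with a value $a_i\in\Q$ for each position $i$ on this branch. If $i$ has the context $(j_1,\dots,j_m)$, we define the \emph{line} and the \emph{point} of $a$ at $i$ recursively by
\[
\ell_i(a)=\big(\kappa(i),p_{j_1}(a),\dots,p_{j_m}(a)\big),\qquad p_i(a)=(\ell_i(a),a_i).
\]
Choose a permutation $g_\ell$ of $\Q$ for every line $\ell$, increasing if the colour of $\ell$ is ordered. This gives a permutation $g$ of the elements, which keeps branches and satisfies $g(a)_i=g_{\ell_i(a)}(a_i)$. By induction on the level, $g$ preserves equality and inequality of lines and of points. These permutations form a group $G$.

\begin{defi}\label{def:tower}
A \emph{tower} over a frame has one sort for each tree, namely a nonempty $G$-invariant set of elements whose branches lie in this tree. Its relations are the following.
\begin{itemize}
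\item For each node $\sigma$, the set $U_\sigma$ of elements whose branch contains $\sigma$.
\item For each node $\sigma$ which is not a leaf, the relation $E_\sigma(a,b)$ which says that the branches of $a$ and $b$ contain the same child of $\sigma$, and that $a_i=b_i$ for all positions $i$ of $\sigma$ and of its ancestors.
\item For positions $i,j$ of equal colour, the relation $a=_{ij}b$ which says that $a$ has the position $i$, that $b$ has the position $j$, that $\ell_i(a)=\ell_j(b)$, and that $a_i=b_j$. In the same way we have $<_{ij}$ if the colour is ordered, and $\neq_{ij}$ otherwise.
\end{itemize}
\end{defi}

The towers in Theorem~\ref{thm:main} have one sort. Several sorts are needed in the proof.

\begin{exa}\label{exa:basic}
A tower of height one without positions is a finite set with all singleton relations. With a single leaf and a single position we obtain $(\Q;<)$ or $(\Q;\neq)$. A single leaf with $m$ positions of distinct ordered colours gives the $m$-th algebraic power of $(\Q;<)$. If the $m$ positions share one ordered colour and the sort is $\Q^m_\nearrow$, we obtain the structure $\mathfrak J^<(m)$ from~\cite{BB26}. With several such leaves we obtain the relations listed in Corollary~\ref{cor:actions}.
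\end{exa}

\begin{exa}
Take two towers with one sort each and with disjoint sets of colours. Attaching a copy of the second frame to each leaf of the first gives a tower on the direct product. Suppose that we also give each copy its own colours, and add the positions of the branch above it to all its contexts. Then we obtain the lexicographic product, whose group is the wreath product. For the disjoint union, make the heights equal using nodes without positions, and add a common root.
\end{exa}

Positions of level one are called \emph{top positions}. Their lines are just their colours. The \emph{top} of an element is the tuple of its values at top positions. The \emph{pattern} of a tuple of tops records how values of equal colour compare: by $<$ and $=$ for ordered colours, and by $=$ for unordered ones.

\begin{lem}\label{lem:hom}
Every map from a finite subset of a tower to the tower which preserves the relations extends to an element of $G$. In particular, towers are homogeneous and their polymorphisms preserve all orbits of tuples. The orbit of a tuple does not change if its tops are replaced by tops with the same pattern.
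\end{lem}
\begin{proof}
Such a map preserves branches. By induction on the level it preserves equality and inequality of lines and of points: lines are compared through points of lower levels, and two points on a common line satisfy one of the given relations. So it induces a finite partial injection on each line, increasing if the line is ordered. Extend these to permutations $g_\ell$. For the last statement, take $g_\ell$ to be the identity for all lines of level greater than one.
\end{proof}

\subsection{Fixing the Top Level}\label{sect:residual}
Suppose that $h\geq1$ and that every root has exactly one child. An element then consists of its top and of the remaining data, which we call its \emph{tail}. Let $Y$ be a finite set, and for $y\in Y$ choose a sort and the top $u_y$ of some element of that sort. The tails of the elements of that sort with top $u_y$ form the $y$-th sort of a tower of height $h-1$, the \emph{residual tower}. Its frame has a separate copy of the appropriate subtree for each $y$. The top positions are deleted from the contexts; their points and their places in the context become part of the colour.

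We identify a tail in the $y$-th sort with the element that has this tail and the top $u_y$. Two lines of the residual tower are then equal if and only if they are equal in the original tower. So the relations of the residual tower are restrictions of the original ones, and its automorphisms extend to automorphisms that fix all top lines pointwise.

For a polymorphism $f$ of the tower, let $f^u$ be the operation on the residual tower which applies $f$ and then resets the top to $u_y$. Applying $f$ to tuples with the same tops preserves their pattern. By Lemma~\ref{lem:hom}, the reset therefore does not change the orbit of the result. Thus
\begin{equation}\label{eq:reset}
\text{$f^u$ preserves the restriction of each $G$-invariant relation preserved by $f$.}
\end{equation}
A trivialisation can be pulled back along $f\mapsto f^u$. So if an expansion of a tower by invariant relations is tame, then so is any expansion of a residual tower by restrictions of these relations.

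\section{Guides}\label{sect:guides}

Fix integers $k\geq3$ and $d\geq1$.

\subsection{Systems}
A \emph{system} $I$ consists of the following.
\begin{itemize}
\item Finitely many colours, each with a copy of $(\Q;<)$. The points of these orders are called \emph{parameters}, and $\Gamma$ denotes the product of their automorphism groups.
\item A finite set $V$ of variables. Each $x\in V$ has a \emph{sort} $D_x$, which is a $\Gamma$-invariant subset of a disjoint union of at most $d2^d$ products of at most $d$ of these orders.
\item For each nonempty $X\subseteq V$ of size at most $k$, a $\Gamma$-invariant \emph{constraint} $R_X\subseteq\prod_{x\in X}D_x$, such that $R_X|_Y\subseteq R_Y$ for $Y\subseteq X$.
\end{itemize}
From now on $X$ and $Y$ denote such sets of variables. If we specify only some constraints, then $R_X$ consists of the tuples that satisfy all specified constraints within $X$. A \emph{solution} is an element of $\prod_{x\in V}D_x$ which satisfies all constraints.

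In a \emph{tower system}, the $D_x$ are the sorts of a tower with at most $d$ leaves per tree and at most $d$ positions per branch, and the constraints are $G$-invariant. Each variable has its own tree; we copy trees, with their colours, when necessary, and we delete unused nodes. Note that $\Gamma$ acts by elements of $G$. Polymorphisms and tameness of a tower system refer to the tower expanded by the constraints.

The \emph{type} of a tuple over a finite set $C$ of parameters is its orbit under the pointwise stabiliser of $C$ in $\Gamma$. It is determined by the types of the pairs of its entries. Let $I'$ be another system and let $\pi\colon V'\to V$. A \emph{map} of arity $n$ is a family of possibly partial functions $\phi_y\colon D_{\pi(y)}^n\to D'_y$, for $y\in V'$. It is \emph{canonical over} $C_1,\dots,C_n$ if, for all $y,y'$, the type of $(\phi_y(a_1,\dots,a_n),\phi_{y'}(b_1,\dots,b_n))$ depends only on the types of the pairs $(a_i,b_i)$ over $C_i$. When no parameters are mentioned, the $C_i$ are empty. Stabilisers of finite sets in $\Gamma$ are extremely amenable, so compactness and~\cite{BP21} give the following.

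\begin{lem}[Canonisation]\label{lem:canon}
Suppose that for each finite set $S$ of elements we are given an $n$-ary map $f_S$ defined on $S$. Then there is a total map, canonical over $C_1,\dots,C_n$, which agrees on each finite set with some $\delta\circ f_S\circ(\gamma_1,\dots,\gamma_n)$, where $\delta\in\Gamma'$ and $\gamma_i\in\Gamma$ fixes $C_i$ pointwise.
\end{lem}

\subsection{The Maltsev Relaxation}
A \emph{diagram} $J$ consists of finite sets $J(X)$ and compatible maps $J(X)\to J(Y)$ for $Y\subseteq X$. Morphisms and polymorphisms of diagrams are families of functions that commute with these maps. A solution is a compatible choice of one element of each $J(X)$. If $P$ is a family of sets of tuples which is closed under restriction, then $P/C$ denotes the diagram of their types over $C$.

If $R/\emptyset$ has a solution, then so has the system. Indeed, since $k\geq3$, the chosen types define a linear preorder on the coordinates of each colour, and this preorder can be realised in $\Q$.

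Let $N=N(k,d)$ bound the number of types in $\prod_{x\in X}D_x$ for all systems. Let $\mathcal V$ be the variety generated by all algebras with at most $N$ elements and a single operation which is Maltsev. For a finite set $S$, the free algebra $\mathbf F(S)$ of $\mathcal V$ is finite. Applying the functor $\mathbf F$ to a diagram $J$ gives a diagram $\mathbf F(J)$. We call $J$ \emph{feasible} if $\mathbf F(J)$ has a solution.

\begin{lem}\label{lem:feasible}
\leavevmode
\begin{enumerate}
\item If $J$ is feasible and has a morphism to $J'$, then $J'$ is feasible.
\item Finite products of feasible diagrams are feasible.
\item A feasible diagram with a Maltsev polymorphism and with sets of size at most $N$ has a solution.
\item Feasibility of diagrams with sets of bounded size can be decided in polynomial time.
\end{enumerate}
\end{lem}
\begin{proof}
The first item holds because $\mathbf F$ is a functor. For $u\in\mathbf F(S)$ and $v\in\mathbf F(S')$, replace each generator $a$ in $u$ by the image of $v$ under $b\mapsto(a,b)$. This defines a function $\mathbf F(S)\times\mathbf F(S')\to\mathbf F(S\times S')$ which is natural in $S$ and in $S'$, and proves the second item. In the third item every $J(X)$ is an algebra in $\mathcal V$, and evaluation of terms is a morphism $\mathbf F(J)\to J$. The last item follows from~\cite{BD06}, since $\mathbf F(J)$ is an instance of the CSP over a fixed finite family of Maltsev algebras.
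\end{proof}

\subsection{Guides and Their Images}

\begin{defi}
Let $P$ be a family of nonempty finite sets $P(X)\subseteq R_X$ with $P(X)|_Y=P(Y)$ for $Y\subseteq X$.
\begin{itemize}
\item $P$ is a \emph{$(0,c)$-guide} if $P/C$ is feasible whenever $|C|\leq c$.
\item $P$ is an \emph{$(r+1,c)$-guide} if for all $X$ and $a\in P(X)$ there is an $(r,c)$-guide $P'\subseteq P$ with $P'(X)=\{a\}$. We call $P'$ a \emph{peek} at $a$.
\end{itemize}
An $(r,r)$-guide is said to have \emph{depth} $r$.
\end{defi}

A guide remains a guide if $r$ or $c$ is decreased. The restrictions of a solution form a guide of every depth.

\begin{lem}\label{lem:image}
Let $P_1,\dots,P_n$ be $(r,c+dc')$-guides of $I$. Let $\phi$ be a map to $I'$ which is defined on their values and is canonical over sets $C_i$ of size at most $c$. Suppose that the sets
\[
P'(X')=\{\phi(a_1,\dots,a_n)\mid a_i\in P_i(\pi(X'))\text{ for all }i\}
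\]
satisfy the constraints of $I'$. Then $P'$ is an $(r,c')$-guide.
\end{lem}
\begin{proof}
The restriction maps of $P'$ are surjective because those of the $P_i$ are. We use induction on $r$. If $r>0$, a peek at $\phi(a_1,\dots,a_n)$ is obtained by applying $\phi$ to peeks at the $a_i$.

Let $r=0$ and $|C'|\leq c'$. For each parameter in $C'$, take the largest coordinate of the same colour which occurs in $P'$ and does not exceed it, if there is one. It is a coordinate of some $\phi_y(b_1,\dots,b_n)$. Add the coordinates of $b_i$ to $C_i$, for each $i$. The resulting sets $C_i'$ have size at most $c+dc'$. By canonicity, the type over $C'$ of a tuple $\phi(a_1,\dots,a_n)$ in $P'$ is determined by the types of the $a_i$ over $C_i'$. So the feasible diagram $X'\mapsto\prod_i(P_i/C_i')(\pi(X'))$ has a morphism to $P'/C'$.
\end{proof}

The loss in Lemma~\ref{lem:image} depends neither on $n$ nor on the number of variables. We say that a construction turns sufficiently deep guides into \emph{deep} guides if any prescribed depth $r$ of the result is guaranteed by an initial depth that depends only on $r$, $k$, and $d$. This applies to any bounded sequence of steps, each of which passes to peeks or uses Lemma~\ref{lem:image} with $c\leq kd$.

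Let $\cC$ be a closed clone which contains $\Gamma$ and preserves the constraints. The \emph{$\cC$-closure} of a guide $P$ is the system with the constraints
\[
\overline P(X)=\{f(a_1,\dots,a_n)\mid f\in\cC,\ a_1,\dots,a_n\in P(X)\}\subseteq R_X
\]
and with the sorts $\overline P(\{x\})$. If $\cC$ is the polymorphism clone of a tame tower system, then the closure is a tame tower system too.

\begin{lem}\label{lem:closure}
If $P$ is sufficiently deep and $a\in\overline P(X)$, then the closure has a deep guide $Q$ with $Q(X)=\{a\}$.
\end{lem}
\begin{proof}
Write $a=f(a_1,\dots,a_n)$ and canonise $f$ over the sets of coordinates of the $a_i$. After composing with an element of $\Gamma$, the resulting operation in $\cC$ still maps $(a_1,\dots,a_n)$ to $a$. Apply it to peeks at the $a_i$.
\end{proof}

\begin{lem}\label{lem:algorithm}
Fix $r$ and $c$. Given finite sets $P(X)\subseteq R_X$, one can decide in polynomial time whether $P$ contains an $(r,c)$-guide.
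\end{lem}
\begin{proof}
For $r=0$, delete tuples until $P(X)|_Y=P(Y)$ holds throughout, and reject if a set becomes empty. Then test $P/C$ for feasibility for every $C$ of size at most $c$. Only the location of $C$ relative to the coordinates in $P$ matters, so there are polynomially many tests, and their diagrams have sets of bounded size.

For $r+1$, repeatedly delete any $a\in P(X)$ such that no $(r,c)$-guide remains when $P(X)$ is replaced by $\{a\}$. No tuple of an $(r+1,c)$-guide is ever deleted. What is left is empty or is an $(r+1,c)$-guide.
\end{proof}

\subsection{The Maltsev Lemma}
Let $S$ be a family of nonempty finite sets $S_x\subseteq D_x$. The system $I[S]$ has a variable $(x,t)$ of sort $D_x$ for each $x\in V$ and $t\in S_x$. For each $t\in R_X$ with entries in $S$, it has the constraint $R_X$ on the variables $(x,t_x)$, $x\in X$. Its solutions are the partial endomorphisms of $I$ with domain $S$.

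\begin{lem}\label{lem:maltsev}
Let $I$ be a system such that $R/\emptyset$ is feasible, and let $H$ be a canonical ternary operation that preserves its constraints. Suppose that for every $X$, every $a\in R_X$, every $S$, and for both $\phi(s,t)=H(s,s,t)$ and $\phi(s,t)=H(t,s,s)$, the system $I[S]$ has a solution $e$ with
\[
e(x,t)=\phi(a_x,t)\qquad\text{for all }x\in X\text{ and }t\in S_x.
\]
Then $I$ has a solution.
\end{lem}
\begin{proof}
The operation $H$ induces a polymorphism of $J=R/\emptyset$, which we also call $H$. Canonising the given partial endomorphisms shows that, for each $a\in J(X)$, both $t\mapsto H(a,a,t)$ and $t\mapsto H(t,a,a)$ are $X$-components of endomorphisms of $J$.

Let $\rho$ be a retraction of $J$ with an image $U$ of minimum size. Every endomorphism of $U$ is bijective. In particular $\alpha(t)=\rho H(t,t,t)$ is an automorphism of $U$, and $H'=\alpha^{-1}\rho H$ is an idempotent polymorphism of $U$. For $a\in U(X)$, the functions
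\[
\lambda_a(t)=H'(t,a,a)\qquad\text{and}\qquad\mu_a(t)=H'(a,a,t)
\]
are components of endomorphisms of $U$. So they are permutations of $U(X)$, and they fix $a$. Choose $q$ such that $\lambda_a^{q+1}$ and $\mu_a^{q+1}$ are the identity for all $X$ and $a$. Then
\[
M(x,y,z)=H'\big(\lambda_y^q(x),\,y,\,\mu_y^q(z)\big)
\]
is a term in $H'$, and satisfies $M(x,y,y)=x$ and $M(y,y,z)=z$. Since $U$ is feasible, it has a solution by Lemma~\ref{lem:feasible}. Hence so have $J$ and $I$.
\end{proof}

\section{Removing the Top Labels}\label{sect:labels}

We prove the following statement for all $h\geq0$ and $n\in[d]$.

\medskip
\noindent$(\Sol_{h,n})$\quad\emph{There is an $r$ such that every tame tower system of height $h$, in which each root has at most $n$ children and which has a guide of depth $r$, has a solution.}
\medskip

\noindent For $h=0$ all sorts are singletons and the statement is trivial. It also implies a slightly stronger version of itself.

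\begin{lem}\label{lem:singletons}
If $(\Sol_{h,n})$ holds, then the solution can be chosen to agree with the guide at every variable where the guide has only one value.
\end{lem}
\begin{proof}
Take a solution of the closure of the guide under all polymorphisms. By Lemma~\ref{lem:hom}, the constraint of the closure on any two of these variables is a single $G$-orbit. All relations of the tower are at most binary, so an element of $G$ takes the values of the solution at these variables to those of the guide.
\end{proof}

Let $\cC$ be the polymorphism clone of a tame tower system of height $h\geq1$. The \emph{label} of an element is the node of depth one on its branch. Because of the relations $E_\sigma$ and $U_\sigma$, the clone $\cC$ acts on the labels of each sort by idempotent operations. These finite algebras have a common Taylor term: otherwise their product would have a two-element factor on which $\cC$ acts by projections, and this would give a trivialisation. Given a guide $P$, let $A_x$ be the subalgebra generated by the labels in $P(\{x\})$.

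\begin{lem}\label{lem:strong}
Fix a kind of strong subuniverse. Let $W$ be a set of variables $x$ such that $A_x$ has a proper subuniverse of this kind. If the kind is PC, assume that these $A_x$ have no proper binary absorbing or central subuniverse. If $P$ is sufficiently deep, then its $\cC$-closure has a deep guide whose labels generate a proper subalgebra of $A_x$ for every $x\in W$.
\end{lem}
\begin{proof}
Let $P_1,\dots,P_m$ consist of one peek at each tuple of $P$ on at most two variables. For $x\in W$ let $L_x$ be the set of $m$-tuples whose $i$-th entry is a label from $P_i(\{x\})$. The tables of the $m$-ary operations of $\cC$ form a subalgebra
\[
\mathbf R\leq\prod_{x\in W}A_x^{L_x}.
\]
Let $A_{xy}\leq A_x\times A_y$ be generated by the pairs of labels in $P(\{x,y\})$; thus $A_{xx}$ is the diagonal. Because of the peeks on $\{x,y\}$, the projection of $\mathbf R$ to any coordinates $(x,e)$ and $(y,e')$ contains $A_{xy}$. In particular $\mathbf R$ is subdirect.

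We successively choose proper subuniverses $B_x$ of the fixed kind such that $A_{xy}$ always meets $B_x\times B_y$. Suppose that this has been done on $W'\subseteq W$. Let $\mathbf R'$ consist of the elements of $\mathbf R$ whose coordinates $(x,e)$ lie in $B_x$ for all $x\in W'$. By Theorem~\ref{thm:strong}, $\mathbf R'$ is nonempty. Let $y\in W\setminus W'$ and $e'\in L_y$. By the same theorem, the projection $B$ of $\mathbf R'$ to $(y,e')$ is of the fixed kind. If $B\neq A_y$, put $B_y=B$. Otherwise let $B_y$ be any proper subuniverse of this kind.

In both cases some $f\in\mathbf R'$ has $f(y,e')\in B_y$. For $x\in W'$, choose $e\in L_x$ such that $(e_i,e_i')$ is a pair of labels from $P_i(\{x,y\})$ for each $i$. Then $(f(x,e),f(y,e'))$ lies in $A_{xy}\cap(B_x\times B_y)$, as required.

When $W'=W$, an element of $\mathbf R'$ is the table of an operation that maps $L_x$ into $B_x$ for every $x\in W$. Canonisation does not change its action on labels. Apply the canonised operation to $P_1,\dots,P_m$.
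\end{proof}

\begin{prop}\label{prop:labels}
For $h\geq1$ and $n\geq2$, the statement $(\Sol_{h,n-1})$ implies $(\Sol_{h,n})$.
\end{prop}
\begin{proof}
Keep $\cC$ fixed and apply Lemma~\ref{lem:strong} three times: for binary absorbing, for central, and for PC subuniverses, in this order. Each time let $W$ contain all $x$ such that $|A_x|=n$ and $A_x$ has a proper subuniverse of that kind. We obtain a deep guide for which every $A_x$ of size $n$ has an affine quotient with more than one element. Fix these quotients, and let $H\in\cC$ be canonical and induce a Maltsev operation on all of them. Replace $I$ by the $\cC$-closure of this guide. We verify the hypothesis of Lemma~\ref{lem:maltsev}.

Let $a\in R_X$, $S$, and $\phi$ be given. By Lemma~\ref{lem:closure} there is a deep guide $Q$ with $Q(X)=\{a\}$. In $I[S]$, restrict each variable $(x,t)$ with $|A_x|=n$ to elements whose label is congruent to that of $t$. The result is a tame tower system, since $\cC$ acts on it, and its roots have at most $n-1$ children. The functions $s\mapsto\phi(s,t)$ form a canonical map into this system, because $H$ is Maltsev on the quotients. By Lemma~\ref{lem:image}, the image of $Q$ is a deep guide. At $(x,t)$ with $x\in X$, its only value is $\phi(a_x,t)$. Lemma~\ref{lem:singletons} gives the required solution.
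\end{proof}

\section{Removing the Top Lines}\label{sect:lines}

In this section we assume $(\Sol_{h-1,d})$ and prove $(\Sol_{h,1})$. Let $I$ be a tame tower system of height $h$ in which every root has one child, and let $\cC$ be its polymorphism clone. By a \emph{line} we now mean a line of level one.

\subsection{Polymorphisms on Lines}
The relations $=_{ij}$ show that each $f\in\cC$ induces an operation $f_\ell$ on each line $\ell$. The closure $\cC_\ell$ of the set of these operations is the polymorphism clone of a first-order expansion of $(\Q;<)$ or $(\Q;\neq)$. This expansion is tame, because a trivialisation would pull back to $I$. We orient each ordered line so that Theorem~\ref{thm:BK} applies without reversal.

Call $\ell$ \emph{injective} if $\cC_\ell$ contains a binary injection. All unordered lines are injective, and so are all lines with $\oll\in\cC_\ell$. An argument of a binary operation on $\ell$ is \emph{dominant} if the relation $<$ (for unordered $\ell$, the relation $\neq$) between two inputs in that argument implies the same relation between the outputs.

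\begin{lem}\label{lem:dominant}
A canonical binary $w\in\cC_\ell$ is injective or depends on only one argument, and it has a dominant argument.
\end{lem}
\begin{proof}
Suppose that $w(a,c)=w(b,c')$ with $a<b$. By canonicity, $w(a',c)=w(b,c')$ for all $a'<b$, and so $w$ does not depend on its first argument. Hence $w$ separates any two inputs that differ in an argument on which it depends. Since $w$ is not constant, this proves the first claim, and the second for unordered lines.

Let $\ell$ be ordered. After possibly exchanging the arguments, $w(a,c)<w(b,c')$ whenever $a<b$ and $c>c'$. Given $a<b$ and arbitrary $c,c'$, choose $a<a''<b$ and $c''>\max(c,c')$. Then $w(a,c)<w(a'',c'')<w(b,c')$.
\end{proof}

A guide is \emph{generic} if any two positions on a common injective line have equal values in all its tuples that contain both, or in none. In the first case we call the positions \emph{tied}. This is an equivalence relation, since $k\geq3$.

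\begin{lem}\label{lem:generic}
If $I$ has a sufficiently deep guide, then it has a deep generic guide.
\end{lem}
\begin{proof}
For each injective line, canonisation gives a canonical binary operation in $\cC$ which is injective on that line. By Lemma~\ref{lem:dominant}, if $f$ and $g$ are canonical, then $f(g(x,y),g(y,x))$ is injective on every line on which $f$ or $g$ is. So there are canonical operations in $\cC$ of all arities which are injective on all injective lines. Apply one of them to peeks at all tuples of the given guide. Two positions on an injective line that differ in one of these tuples then differ throughout. All other pairs on that line stay equal.
\end{proof}

\begin{lem}\label{lem:F}
For every ordered line $\ell$ there is a binary $F\in\cC$ with the following properties, on inputs whose second argument has only positive values on $\ell$.
\begin{enumerate}
\item $F$ is canonical over the parameter $0$ of $\ell$.
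\item $F_\ell$ satisfies~\eqref{eq:wall}, and it satisfies~\eqref{eq:pp} if $\ell$ is not injective.
\item On every other line the second argument is dominant. If that line is not injective, then $F$ depends only on the second argument there.
\end{enumerate}
\end{lem}
\begin{proof}
Theorem~\ref{thm:BK} and Lemma~\ref{lem:canon} give an $F_0\in\cC$ which satisfies the second item and is canonical over $\{0\},\emptyset$. Put $F(s,t)=F_0(t,F_0(s,t))$. On $\ell$, the first argument of the outer operation is positive, so the second item still holds. On another line, $F_0$ has a dominant argument by Lemma~\ref{lem:dominant}. Whichever it is, $t$ is dominant for $F$. The last assertion follows from the same lemma.
\end{proof}

\subsection{Pinning a Block}
Let $P$ be a generic guide and $\ell$ an ordered line. A set $Z$ of positions on $\ell$ is \emph{pinned} if each of its members has only one value in $P$, and these values are smaller than all values of the other positions on $\ell$. We call these other positions \emph{active}.

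\begin{lem}\label{lem:pin}
Let $P$ be a sufficiently deep generic guide in which $Z$ is pinned and some position is active. Then there are a nonempty set $T$ of active positions and a canonical unary map $e$, defined on the $\Gamma$-orbits of the values of $P$, such that
\begin{enumerate}
\item $e$ maps $P(X)$ into $R_X$ for every $X$;
\item $Z\cup T$ is pinned in $e(P)$;
\item on tuples of $P$, the map $e$ preserves the pattern on all lines other than $\ell$, and preserves equality and inequality on $\ell$ if $\ell$ is injective.
\end{enumerate}
\end{lem}
\begin{proof}
Replace $I$ by the $\cC$-closure of $P$. We may assume that the smallest value of an active position in $P$ is $0$, and that it is attained at $z_0$. Call an element \emph{admissible} if its values are negative at positions in $Z$, nonnegative at active positions, and zero at $z_0$, as far as it has these positions. Its \emph{zero set} is the set of its active positions with value $0$. Let $P_0$ be a peek in which $z_0$ has the value $0$. All values of $P_0$ are admissible.

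A \emph{source tuple} is a tuple in the $\Gamma$-orbit of a tuple of $P$ whose values on $\ell$ are all positive. For an admissible element $s$ and a source element $t$ of the same sort, let $\Phi(s,t)$ have the tail of $F(s,t)$ and the following top:
\begin{itemize}
\item at positions in $Z$, the values that these have in $P$;
\item on the zero set of $s$, the value $0$;
\item at all other top positions, the values of $t$.
\end{itemize}

\medskip\noindent\textbf{Claim 1.} Let $s\in R_X$ be admissible and let $t$ be a source tuple on $X$. If $\ell$ is injective, assume that any two positions in the zero set of $s$ are tied. Then $\Phi(s,t)\in R_X$.

Since $s$ lies in the closure of $P$, it has the same pattern on $Z$ as $P$, and it has equal values at tied positions. By Lemma~\ref{lem:F}, every relation $<$ or $\neq$ in the pattern of $\Phi(s,t)$ also holds in $F(s,t)$. On lines that are not injective, the same lemma gives this for equalities. On an injective line, positions with equal values in $\Phi(s,t)$ are tied. They therefore have equal values in $s$ and in $t$, and so in $F(s,t)$. Thus the two patterns agree, and the claim follows from $F(s,t)\in R_X$ and Lemma~\ref{lem:hom}.

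\medskip
For a family $S$ of nonempty finite sets of source elements, define $I\langle S\rangle$ like $I[S]$, but with constraints only for source tuples $t$. An element at the variable $(x,t)$ is \emph{standard} if it is admissible and its top is obtained from $t$ and its own zero set by the three rules above.

\medskip\noindent\textbf{Claim 2.} For every $S$, the system $I\langle S\rangle$ has a solution consisting of standard elements in which the zero set at $(x,t)$ depends only on $x$.

The claim implies the lemma. The union $T$ of the zero sets contains $z_0$. As there are only finitely many choices for $T$, one of them works for all $S$. Canonise these solutions, with $\Gamma$ acting on the source elements through an isomorphism $\Q\cong\Q_{>0}$ on $\ell$, and precompose with this isomorphism. The properties listed in the lemma depend only on types, so they hold for the resulting map $e$.

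\medskip
We first prove Claim~2 assuming that $I$ has a deep guide $Q$ of admissible elements whose zero set at each variable is constant, and whose zero positions are all tied if $\ell$ is injective. Then the top of $\Phi(s,t)$ is the same for all $s\in Q(\{x\})$. Fix this top at $(x,t)$. By Section~\ref{sect:residual}, this turns $I\langle S\rangle$ into a tame tower system of height $h-1$. By Claim~1 and Lemma~\ref{lem:image}, the functions $s\mapsto\Phi(s,t)$ map $Q$ to a deep guide of this system. So it has a solution by $(\Sol_{h-1,d})$.

If $\ell$ is injective, we can take $Q=P_0$, since $P$ is generic. Otherwise, Theorem~\ref{thm:BK} and canonisation give an $m\in\cC$ which is canonical over $0$ and realises $\vee$, $\wedge$, or $\oplus$ on $\ell$. It preserves admissibility, and acts on zero sets by union, intersection, or the sum of three sets modulo two. In the case of $\vee$, take for each active position that can be $0$ in $P_0$ a peek of $P_0$ in which it is $0$. In the case of $\wedge$, take for each active position that can be positive in $P_0$ a peek of $P_0$ in which it is positive. In either case, combining $P_0$ and these peeks by an iterate of $m$ gives a suitable $Q$. This is a single use of Lemma~\ref{lem:image}.

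\medskip
It remains to treat the case where $\ell$ is not injective and $m$ realises $\oplus$. Here we use Lemma~\ref{lem:maltsev}. Restrict $I\langle S\rangle$ to admissible elements, and add the constraints that $(x,t)$ and $(x,t')$ have the same zero set. This is a system $I^+$ if we regard the negative and the positive part of $\ell$ as two colours. Let $\cD$ be the clone of all operations that preserve its constraints; they need not preserve the relations of the tower. The clone $\cD$ contains $m$ and all elements of $G$ that fix the point $0$ of $\ell$. By Claim~1, it also contains the unary operation $\Phi$ whose component at $(x,t)$ is $s\mapsto\Phi(s,t)$.

Copying the values at $x$ to all $(x,t)$ turns $P_0$ into a deep guide of $I^+$. Let $K^+$ be its $\cD$-closure, and let $K$ be the restriction of $K^+$ to standard elements. There are at most $2^d$ standard tops at each variable, so $K$ is a system whose colours are those of level greater than one. Its diagram of types is feasible, because $\Phi$ maps the guide into $K$. The operation $H=\Phi\circ m$ preserves the constraints of $K$, and it is canonical on $K$ because $m$ and $F$ are canonical over $0$. A solution of $K$ proves Claim~2, so it suffices to verify the hypothesis of Lemma~\ref{lem:maltsev} for $K$ and $H$.

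Let $a\in K_X$, a family $S'$ of finite sets, and $\phi$ be given. By Lemma~\ref{lem:closure}, $K^+$ has a deep guide $Q$ with $Q(X)=\{a\}$. Obtain $K'$ from $K[S']$ by fixing the top at each variable $(y,w)$ to be the top $u$ of $w$. This is a tower system over a residual tower: its constraints are invariant, since automorphisms that fix the top lines pointwise belong to $\cD$. For admissible $s$, the element $\phi(s,w)$ is standard and has the zero set of $w$, and hence the top of $w$. As $H\in\cD$, the functions $s\mapsto\phi(s,w)$ map $Q$ to a deep guide of $K'$. Its only value at $(y,w)$, for $y\in X$, is $\phi(a_y,w)$. So Lemma~\ref{lem:singletons} finishes the proof, once we have the following.

\medskip\noindent\textbf{Claim 3.} The tower system $K'$ is tame.

Let $\nu(x,z)$ be $m(x,x,z)$ or $m(z,x,x)$. For $f\in\cC$ put
\[
f_\nu(x_1,\dots,x_n,z)=f\big(\nu(x_1,z),\dots,\nu(x_n,z)\big).
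\]
On admissible arguments, all $\nu(x_i,z)$ have the zero set of $z$. Hence $\alpha f_\nu\in\cD$, where $\alpha\in G$ takes the point $f_\ell(0,\dots,0)$ of $\ell$ to $0$. On tuples with the same standard tops, the values of $(f_\nu)^u$ and $\alpha f_\nu$ lie in the same $G$-orbit and have the same signs on $\ell$. They therefore differ by an element of $G$ that fixes $0$. It follows that $(f_\nu)^u$ preserves the constraints of $K'$. By~\eqref{eq:reset} it also preserves the relations of the residual tower. In the same way $m^u$ is a polymorphism of $K'$.

Suppose that $\xi$ is a trivialisation of $K'$. Choose $\nu(x,z)=m(x,x,z)$ if $\xi(m^u)\in\{1,2\}$, and $\nu(x,z)=m(z,x,x)$ otherwise. Then $\xi(\nu^u)=1$. Identifying $x_1,\dots,x_n$ in $f_\nu$ gives the composition of $\nu$ with a unary polymorphism. By Lemma~\ref{lem:hom}, this agrees with $\nu$ on finite sets up to an automorphism. So $\xi((f_\nu)^u)\neq n+1$, and $f\mapsto\xi((f_\nu)^u)$ is a trivialisation of the original system. This contradicts its tameness.
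\end{proof}

\begin{prop}\label{prop:lines}
For $h\geq1$, the statement $(\Sol_{h-1,d})$ implies $(\Sol_{h,1})$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:generic}, there is a deep generic guide $P$. Treat the ordered lines one after another. On each of them, start with $Z=\emptyset$ and apply Lemma~\ref{lem:pin} until no position is active. After any number of steps, the current family is the image of $P$ under a composition of canonical maps, and this composition is canonical. By a single application of Lemma~\ref{lem:image}, the current family is a guide whose depth is bounded below independently of the number of steps. It stays generic, and the patterns on lines treated earlier do not change.

At the end, any two top positions of equal colour compare in the same way in all tuples of the guide. Since $k\geq3$, we can choose tops $u_x$, for $x\in V$, which realise these comparisons. By Lemma~\ref{lem:hom}, replacing the tops by the $u_x$ keeps all constraints satisfied. So the tails form a deep guide of the tame tower system obtained by fixing these tops. It has a solution by $(\Sol_{h-1,d})$, and this is a solution of $I$.
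\end{proof}

\section{Complexity Classification}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k\geq3$ bound the arities of the relations of $\bB$. Let $d$ bound the number of leaves of the frame and the number of positions on a branch, and let $h$ be its height. An instance of $\Csp(\bB)$ with $n$ variables defines a tower system. If it has a solution, then applying an element of $\Gamma$ gives a solution with all values in $[dn]$. In particular, $\Csp(\bB)$ is in NP.

If $\bB$ is not tame, then it primitively positively constructs all finite structures, and $\Csp(\bB)$ is NP-hard~\cite{BOP18}. Suppose that $\bB$ is tame. Then the system of every instance is tame, because the polymorphisms of $\bB$ act on it. Propositions~\ref{prop:labels} and~\ref{prop:lines} prove $(\Sol_{h,d})$ by induction. Let $r$ be the depth in this statement; it depends only on $\bB$. The instance has a solution if and only if it has a guide of depth $r$ with all values in $[dn]$. There are polynomially many tuples with such values, so Lemma~\ref{lem:algorithm} decides this in polynomial time.
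\end{proof}

Corollary~\ref{cor:actions} follows from Example~\ref{exa:basic}, since adding primitively positively definable relations changes neither the polymorphisms nor the complexity of the CSP. The same example shows that Theorem~\ref{thm:main} covers all finite structures with all singleton relations, to which the finite-domain dichotomy reduces (see~\cite{BOP18}).

\section{Conclusion and Open Problems}

We have proved the conjecture of Bodirsky and Pinsker for first-order expansions of towers of every height. In particular, it holds for first-order expansions of the structures obtained from finite sets with named elements, $(\Q;\neq)$, and $(\Q;<)$ by any sequence of disjoint unions, direct products, and lexicographic products, in the signatures described above.

The main remaining problem is to pass from first-order expansions to first-order reducts. This would prove the conjecture for all structures interpretable in $(\Q;<)$, including the class $\mathcal K_=$ of~\cite{BB26}. One difficulty is that this class is not closed under taking model-complete cores~\cite{BBM25}. Another appears as soon as the relation of lying in the same summand is omitted from Corollary~\ref{cor:actions}. Polymorphisms then need not act on the labels, and Section~\ref{sect:labels} no longer applies. Does the corollary hold without this relation?

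The depth in our algorithm, and with it the exponent of the running time, grows with the tower. For finite Taylor templates the exponent can be made independent of the template~\cite{Bod26}. Is there a bound for towers that depends only on the number of positions on a branch and on the arity of the constraints?

\end{document}
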